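\documentclass[leqno,12pt]{article}

\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{cite}
\usepackage[margin=1.3in]{geometry}

\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{alg}[equation]{Algorithm}
\nc{\ip}[2]{\langle #1,#2 \rangle}
\nc{\pf}{\noindent{\bf Proof\ \ }}
\nc{\finpf}{\hfill{$\Box$}\par\medskip}
\nc{\R}{{\bf R}}
\nc{\Rn}{{\bf R}^n}
\nc{\E}{{\bf E}}
\nc{\X}{{\mathcal X}}
\nc{\Y}{{\mathcal Y}}
\nc{\Ex}{{\mathbb E}}
\DeclareMathOperator{\gph}{gph}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rge}{rge}
\DeclareMathOperator{\inT}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{Global Newton methods and \\ self-concordance for monotone operators}
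\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Active-set Newton methods linearize the graph of an operator, and their theory applies near a regular solution. We develop a global theory for arbitrary maximal monotone operators on $\Rn$. Mean curvature flow, in the indefinite geometry that defines monotonicity, gives every such operator a canonical self-concordant smoothing with the optimal parameter $n$. The universal barrier theorem thus extends to monotone operators. Linearizing the smoothed graph solves any solvable monotone inclusion, to within a residual $\epsilon$, in $O(\sqrt n \log(1/\epsilon))$ steps. The same bound holds for an explicit randomized method that needs neither a barrier nor the flow: it simply averages tangent spaces to the original graph.
\end{abstract}
\medskip

\noindent{\bf Key words:} monotone operator, Newton method, self-concordance, active set, mean curvature flow
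\medskip

\noindent{\bf AMS Subject Classification:} 90C33, 47H05, 90C51, 49M15, 53E10.

\section{Introduction}
Lewis and Wylie \cite{lewis-wylie} give a geometric account of Newton's method that applies to generalized equations
\begin{equation} \label{problem}
0 \in \Psi(u) + \Phi(u), \qquad u \in \Rn.
\end{equation}
Solutions correspond to the common points of the sets $\X = \gph\Psi$ and $\Y = \gph(-\Phi)$. At a point of $\X$, one replaces $\X$ by its tangent space, intersects that space with $\Y$, and returns the result to $\X$. This ``semi-linearization'' converges quadratically near a point where the two sets are manifolds crossing transversally. Under partial smoothness \cite{Lewis-active} the tangent space encodes the active constraints, and the scheme is the fast final phase of an active-set method. Related Newton methods relax the smoothness \cite{gfrerer-outrata}, and have semilocal \cite{roubal} and globalized \cite{nghia} versions. Our concern is the cost of the {\em whole} computation. How many linearizations are needed from an arbitrary start, with no regularity at the solution?

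For convex optimization, interior-point theory has a complete answer. By the universal barrier theorem of Nesterov and Nemirovskii \cite{NN}, every convex body or regular cone in $\Rn$ has a self-concordant barrier with parameter $O(n)$, so $O(\sqrt n\log(1/\epsilon))$ Newton steps suffice. The sharp parameter is $n$: see \cite{hildebrand,fox,bubeck-eldan,lee-yue}. For monotone operators and saddle functions, the corresponding theory \cite[Chapter 7]{NN}, \cite{nemirovski} is conditional. It assumes that the operator is smooth and compatible with a barrier, or that it has a suitable convex representation. One can always convert (\ref{problem}) into a larger convex program, by means of Fitzpatrick functions \cite{fitzpatrick}, and appeal to the universal barrier there, but this neither smooths the operator nor works with its graph. For smoothing Newton methods, a bound of interior-point type was proved only recently, for symmetric cones \cite{dai}. For general operators given by resolvents, the guarantees that we know are of order $1/\epsilon$ splitting steps \cite{lieder}, or $n\log(1/\epsilon)$ successive cutting planes \cite{NOR}.

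The linear complementarity problem illustrates what we seek. There, $\Phi$ is affine and $\Psi$ is the normal cone operator for $\Rn_+$, so
\[
\X ~=~ \{(u,v) : u \ge 0,~ v \le 0,~ u_iv_i = 0 ~\forall i\}.
\]
Tangent spaces to $\X$ are guesses at the active set. Path-following methods \cite{KMY} linearize instead the manifolds
\[
\X_t ~=~ \{(u,v) : u > 0,~ u_iv_i = -t ~\forall i\} \qquad (t>0).
\]
These are usually derived from the logarithmic barrier. However, they have another description, involving neither constraints nor an objective. If we measure squared length by the indefinite form $2\ip{u}{v}$, then $\X_t$ is the result of moving $\X$ by its {\em mean curvature} for time $t$. That description makes sense for any maximal monotone operator.

We prove three results. First, the flow exists and is unique for every maximal monotone $\Psi$, after a harmless linear reduction. It produces smooth operators $\Psi_t$ that satisfy exactly the inequalities of the operators $t\nabla F$ for an $n$-self-concordant barrier $F$ (Theorem \ref{universal}), and the parameter $n$ cannot be improved. Secondly, semi-linearization of these operators reduces the residual in (\ref{problem}) to $\epsilon$ within
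\[
\lceil 122\sqrt n\,\log(4\rho/\epsilon) \rceil
\]
steps, where $\rho$ bounds the norm of some point of $\X \cap \Y$ (Theorem \ref{global}). Beyond maximal monotonicity and solvability there is no hypothesis, and no condition number appears. Thirdly, we can dispense with the flow. Replacing the tangent space in the scheme of \cite{lewis-wylie} by an {\em average} of tangent spaces to the original graph, sampled through resolvents, gives the same order of complexity (Theorem \ref{averaged}).

The indefinite view of monotonicity goes back to Minty (see \cite[Chapter 12]{VA}), and is prominent in optimal transport \cite{KMW}. Hildebrand \cite{hildebrand-projective} interpreted the self-concordance of barriers as a curvature bound. The flow itself is known to geometers: see \cite{ecker} for hypersurfaces and \cite{huang} for gradient graphs. Closest to our needs, Lambert and Lotay \cite{lambert-lotay} prove long-time existence for smooth spacelike graphs of any codimension, with curvature bounds that depend on the dimensions. We need nonsmooth initial sets, on which the form may vanish, and a dimension-free curvature bound. Our maximum principles follow the pattern of those for the elliptic analogues in \cite{calabi,ishihara,SST}. Gaussian averaging of derivatives is the ``statistical linearization'' of nonlinear filtering \cite{posterior}, and we start both algorithms with the regularization of Halpern \cite{halpern}.

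Our bounds count linearizations, in exact arithmetic. Like the universal barrier, the flow is not usually available in closed form. The averaged method is explicit, but calls for resolvents in a changing metric. For a single unstructured operator, these can be as hard as the original problem. The method is therefore meant for the usual setting of splitting algorithms, where $\Psi$ is a product of simpler operators and $\Y$ is an affine space coupling them. Each resolvent then involves just one factor.

\section{Monotone manifolds}
We equip the space $\E = \Rn \times \Rn$ with the forms
\[
\big[(u,v),(u',v')\big] = \ip{u}{v'} + \ip{u'}{v}, \qquad Q(z) = [z,z].
\]
Orthogonality in $\E$ always refers to these forms, whereas $|\cdot|$ and ``dist'' are Euclidean. For linear and bilinear maps, $\|\cdot\|$ is the operator norm, and $\|\cdot\|_F$ denotes the Frobenius norm. A vector $w$, or a line in the direction $w$, is {\em null} if $Q(w)=0$. A set $\X$ is {\em monotone} if $Q \ge 0$ on $\X-\X$, and {\em antimonotone} if $Q \le 0$ there. The maximal such sets are the graphs of maximal monotone operators and of their negatives, respectively.

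A {\em frame} consists of an origin $y \in \E$ and linear maps $A,B \colon \Rn \to \E$ satisfying
\[
Q(Ap+Bq) = |p|^2 - |q|^2 \quad \mbox{for all}~ p,q \in \Rn.
\]
It assigns the coordinates $(p,q)$ to the point $y+Ap+Bq$. The {\em standard} frame, with coordinates $p = (u+v)/\sqrt2$ and $q = (u-v)/\sqrt2$, also preserves the Euclidean norm. By Minty's theorem \cite[Chapter 12]{VA}, a set is maximal monotone exactly when it has the form
\[
\X = \big\{ \big(p,\varphi(p)\big) : p \in \Rn \big\}
\]
in the standard frame, for a nonexpansive {\em graph function} $\varphi \colon \Rn \to \Rn$. Since monotonicity depends only on $Q$, the same is true in {\em every} frame. Symmetrically, a maximal antimonotone set has the form $\{(\psi(q),q) : q \in \Rn\}$ in every frame, with $\psi$ nonexpansive. This freedom to choose the frame drives all our estimates.

We call a maximal monotone set $\X$ {\em spacelike} if $\varphi$ is $C^{(\infty)}$-smooth and $\|D\varphi\| < 1$ everywhere. Equivalently, $\X$ is a smooth manifold on which $Q$ induces a Riemannian metric. In any frame this metric is the matrix $g = I - D\varphi^T D\varphi$, whose inverse has entries $g^{ij}$. The {\em normal space} at a point $x$, meaning the orthogonal complement of the tangent space $T_\X(x)$, is negative definite. Hence $x$ is the origin of an {\em adapted} frame, in which $\varphi(0)=0$ and $D\varphi(0)=0$.

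The {\em second fundamental form} $h$ is the normal component of the second derivative of any parametrization of $\X$. Given an orthonormal tangent basis $(e_i)$, we write $h_{ij} = h(e_i,e_j)$. The {\em mean curvature} is the vector $H = \sum_i h_{ii}$. For each {\em unit} normal $\nu$, meaning $Q(\nu)=-1$, we define a symmetric matrix $S^\nu$ with entries $-[h_{ij},\nu]$.

\begin{lem}[Curvature in coordinates] \label{coordinates}
If a spacelike set satisfies $\|S^\nu\| \le 1/r$ for all unit normals $\nu$, then in every frame
\[
\big|D^2\varphi[a,a']\big| ~\le~ \frac1r \sqrt{\ip{a}{ga}\ip{a'}{ga'}} ~\le~ \frac{|a||a'|}{r}
\quad \mbox{for all}~ a,a' \in \Rn.
\]
If in fact $\|S^\nu\|_F \le 1/r$, then also $\big|\sum_{i,j} g^{ij}\partial_i\partial_j\varphi\big| \le \sqrt n / r$.
\end{lem}

\pf
For any unit vector $b \in \Rn$, the vector $\nu = (D\varphi^Tb,b)$ is normal, and $0 < -Q(\nu) \le 1$. The tangent vectors $e = (a,D\varphi\, a)$ and $e' = (a',D\varphi\, a')$ satisfy $[h(e,e'),\nu] = -\ip{D^2\varphi[a,a']}{b}$, which gives the first claim. For the second, take the trace with respect to $g$ and use the inequality $|\tr S| \le \sqrt n\|S\|_F$.
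\finpf

Some maximal monotone sets, like the graph of the zero operator, contain null lines. We call the others {\em reduced}. Null lines play the role of lines in a convex set, or of equations defining its affine hull, and we can factor them out.

\begin{lem}[Removing null lines] \label{reduction}
A maximal monotone set $\X$ is reduced if and only if no nonzero null vector is orthogonal to $\X-\X$. In general, the null vectors orthogonal to $\X-\X$ form a subspace $W$. If $0 \in \X$, then $\X + W = \X \subset W^\perp$, and $\X/W$ is a reduced maximal monotone subset of $W^\perp/W$, a copy of the space $\E$ with $n$ replaced by $n - \dim W$. Every maximal monotone subset of this quotient has maximal monotone preimage in $\E$.
\end{lem}

\pf
For any null vector $w$ we have
\begin{equation} \label{null}
Q(x+sw-z) = Q(x-z) + 2s[w,x-z] \qquad (s \in \R).
\end{equation}
Hence the direction of any null line in $\X$ is orthogonal to the span $L$ of $\X-\X$. Conversely, if $w \in L^\perp$ is null, then $\X+\R w$ is monotone, so it equals $\X$, and $w \in L$. Thus $W = L \cap L^\perp$, and the claims about $\X/W$ follow. Lastly, by (\ref{null}), a point monotonically related to the preimage of a maximal monotone set must lie in $W^\perp$, and hence in that preimage.
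\finpf

\section{A canonical flow}
By a {\em flow} we mean a family of spacelike sets $\X_t$, for $t>0$, whose graph functions $\varphi_t(p)$ are smooth in $(p,t)$ and satisfy
\begin{equation} \label{flow}
\partial_t\varphi ~=~ \sum_{i,j} g^{ij}\partial_i\partial_j\varphi.
\end{equation}
This equation says that the normal velocity of $\X_t$ is $H$, so it does not depend on the frame. Starting from a maximal monotone set $\X$, we seek a flow with two properties:
\begin{align}
\|S^\nu\|_F^2 &\le \frac{1}{2t} && \mbox{for all unit normals $\nu$ to $\X_t$,} \label{curvature} \\
Q(x-z) &\ge -2nt && \mbox{for all $x \in \X_t$ and $z \in \X$.} \label{gap}
\end{align}
Write $r(t) = \sqrt{2t}$. For times $0 < s \le t$, and $\eta = \sqrt n\big(r(t)-r(s)\big)$, property (\ref{curvature}) implies, in every frame,
\begin{equation} \label{estimates}
\|D^2\varphi_t\| \le \frac{1}{r(t)}, \qquad
|\varphi_t - \varphi_s| \le \eta, \qquad
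\|D\varphi_t - D\varphi_s\| \le 2\sqrt{\frac{\eta}{r(s)}}.
\end{equation}
The first two inequalities come from Lemma \ref{coordinates}. For the third, a central difference with step $\ell$ gives the bound $\eta/\ell + \ell/r(s)$, which we minimize over $\ell$.

We begin with a case that is effectively compact.

\begin{lem}[Periodic flows] \label{periodic}
Suppose that $\X$ is spacelike and that its standard graph function $\varphi_0$ is periodic in each variable. Then equation (\ref{flow}) has a smooth periodic solution for all $t \ge 0$, starting from $\varphi_0$, and this solution is a flow satisfying (\ref{curvature}) and (\ref{gap}). If $\varphi_0$ is the gradient of a periodic function, then so is each $\varphi_t$.
\end{lem}

\pf
Equation (\ref{flow}) is a quasilinear, strongly parabolic system on a torus. It therefore has a unique smooth spacelike solution on a maximal interval $[0,T)$, with $T>0$ \cite[Chapter 15]{taylor}. We first work on that interval, reparametrizing so that each point moves with velocity $H$. The metric then satisfies $\partial_t g = -2[H,h]$. We sum over repeated indices, and denote the covariant derivative and Laplacian on $\X_t$ by $\nabla$ and $\Delta$.

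We need the evolution of $h$, which we derive just as in Euclidean space \cite{andrews-baker}. Transport the orthonormal basis $(e_i)$ so that each $\partial_t e_i$ is normal, and let $\nabla_t$ denote the normal component of the time derivative. Differentiating the definition of $h$ shows
\[
\nabla_t h_{ij} = \nabla_i\nabla_j H + [H,h_{ik}]h_{kj}.
\]
By the Codazzi equations, $\nabla_i\nabla_jH = \Delta h_{ij} + (\nabla_i\nabla_k - \nabla_k\nabla_i)h_{kj}$. We evaluate the commutator by the equations of Gauss and Ricci,
\[
R(e_i,e_k)e_j = \big([h_{kj},h_{il}] - [h_{ij},h_{kl}]\big)e_l, \qquad
R^\perp(e_i,e_k)\nu = [\nu,h_{kl}]h_{il} - [\nu,h_{il}]h_{kl}.
\]
The terms containing $H$ cancel, leaving
\[
(\nabla_t - \Delta)h_{ij} = [h_{ij},h_{kl}]h_{kl} + [h_{ik},h_{kl}]h_{lj} + [h_{jk},h_{kl}]h_{li} - 2[h_{ik},h_{jl}]h_{kl}.
\]
Choose an orthogonal basis of unit normals $\nu_\beta$, with matrices $S_\beta = S^{\nu_\beta}$, and put $S = S_1$. Since $[h_{ij},h_{kl}] = -\sum_\beta (S_\beta)_{ij}(S_\beta)_{kl}$, the coefficient of $\nu_1$ on the right-hand side is the $(i,j)$ entry of the matrix
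\[
-\sum_\beta \Big( \tr(SS_\beta)S_\beta + S_\beta^2S + SS_\beta^2 - 2S_\beta SS_\beta \Big).
\]
The inner product of this matrix with $S$ is
\begin{equation} \label{reaction}
-\sum_\beta \Big( \big(\tr(SS_\beta)\big)^2 + \|SS_\beta - S_\beta S\|_F^2 \Big) ~\le~ -\|S\|_F^4.
\end{equation}

Now fix $T' < T$, and maximize $t\|S^\nu\|_F^2$ over all times $t \le T'$, all points, and all unit normals. By periodicity the maximum is attained. Suppose that it is positive, and call the maximizing normal $\nu_1$. Extend $\nu_1$ by parallel transport in the normal bundle, first along radial geodesics and then in time, so that $\nabla\nu_1$, $\Delta\nu_1$ and $\nabla_t\nu_1$ vanish at the maximizing point. There, by (\ref{reaction}),
\[
0 ~\le~ (\partial_t - \Delta)\big(t\|S\|_F^2\big) ~\le~ \|S\|_F^2 - 2t\|S\|_F^4.
\]
This proves (\ref{curvature}) on $(0,T)$.

Next we show that the system stays uniformly parabolic. For fixed $a \in \Rn$, the function $\ell = \ip{a}{p}$ is linear on $\E$, so $\partial_t\ell = \Delta\ell$. By the Gauss equation, $\partial_tg + 2\Ric = 2\sum_\beta S_\beta^2$, which is positive semidefinite. Bochner's formula then gives
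\[
(\partial_t - \Delta)\,Q(\nabla\ell) ~=~ -2\|\nabla^2\ell\|_F^2 - (\partial_tg + 2\Ric)(\nabla\ell,\nabla\ell) ~\le~ 0.
\]
The function $Q(\nabla\ell) = \ip{a}{g^{-1}a}$ is periodic, so its maximum does not increase. Hence $g^{-1}$ is bounded.

Suppose that $T$ were finite. By (\ref{estimates}), on $[T/2,T)$ the coefficients $g^{ij}$ are uniformly H\"older continuous in $(p,t)$. Each component of $\varphi$ thus solves a uniformly parabolic linear equation with H\"older coefficients. Repeated use of the interior Schauder estimates \cite[Chapter 8]{krylov} bounds all derivatives of $\varphi$ as $t \uparrow T$, so the solution extends past $T$. We conclude $T = \infty$.

To prove (\ref{gap}), return to the parametrization $Z = (p,\varphi_t(p))$. The operator $\mathcal L = \partial_t - g^{ij}\partial_i\partial_j$ annihilates $Z$, and $[\partial_iZ,\partial_jZ] = g_{ij}$. Hence, for any $z \in \E$,
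\begin{equation} \label{caloric}
\mathcal L\big(Q(Z-z) + 2nt\big) = 0.
\end{equation}
If $z \in \X$, then the function in parentheses is nonnegative at $t=0$. It tends to $+\infty$ with $|p|$, uniformly for bounded $t$, so by the maximum principle it stays nonnegative.

Finally, suppose that at some time $\varphi_t$ is the gradient of a periodic function $w$. The scalar parabolic equation $\partial_tw = \tr\artanh(D^2w)$ has a smooth periodic solution for a short time thereafter \cite[Chapter 8]{lunardi}, and its gradient solves (\ref{flow}). By uniqueness, $\varphi$ remains such a gradient for a short time. Since the property is closed, it persists forever.
\finpf

None of these bounds depends on the initial set, so we can pass to the limit.

\begin{thm}[Canonical flow] \label{canonical}
For every reduced maximal monotone set $\X$, there is exactly one flow satisfying (\ref{gap}). This flow also satisfies (\ref{curvature}). If the standard graph function of $\X$ is a gradient, then so is that of each set $\X_t$.
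\end{thm}

\pf
We work in the standard frame. The graph function $\varphi_0$ of $\X$ is a locally uniform limit of maps $\varphi_0^j$ of the kind in Lemma \ref{periodic}. To see this, choose a compactly supported smooth function $\chi \colon \Rn \to [0,1]$, equal to one on a large ball, with $(1+|p|)|D\chi|$ and $(1+|p|)^2\|D^2\chi\|$ uniformly small: a slowly varying function of $\log|p|$ will do. The Lipschitz constant of $\chi\varphi_0$ then barely exceeds one. Multiply by a constant just less than one, mollify, and extend periodically with a large period. If $\varphi_0$ is a gradient, apply these operations to its potential instead.

The corresponding flows $\varphi^j_t$ satisfy (\ref{estimates}), where the middle inequality also holds for $s=0$. Along a subsequence, therefore, $\varphi^j$ and $D\varphi^j$ converge locally uniformly on $\Rn \times (0,\infty)$, to a map $\varphi$ and its derivative $D\varphi$. The graphs $\X_t$ of the maps $\varphi_t$ satisfy (\ref{gap}).

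We claim $\|D\varphi\| < 1$ everywhere. Otherwise $|D\varphi_t(p)a| = 1$ for some $p$, some $t>0$, and some unit vector $a$. Define
\[
\gamma_j(s) = 1 - |D\varphi^j_t(p+sa)a|^2 \qquad (s \in \R).
\]
Lemma \ref{coordinates} shows $|D^2\varphi^j_t(p+sa)[a,a]| \le \gamma_j(s)/r(t)$, and hence $|\gamma_j'| \le 2\gamma_j/r(t)$. Since $\gamma_j(0) \to 0$, the functions $\gamma_j$ tend to zero locally uniformly, and so do these second derivatives. Thus $\X_t$ contains a null line. By (\ref{gap}) and (\ref{null}), its direction is orthogonal to $\X-\X$, contradicting Lemma \ref{reduction}.

On each compact subset of $\Rn \times (0,\infty)$, the equations for $\varphi^j$ are therefore parabolic, with H\"older coefficients, uniformly for large $j$. The Schauder estimates make the convergence smooth. Hence $(\X_t)$ is a flow and satisfies (\ref{curvature}). Symmetry of the derivatives $D\varphi^j_t$ also passes to the limit.

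For uniqueness, consider two flows $(\X_t)$ and $(\X'_t)$ satisfying (\ref{gap}). Given $x \in \X_t$ and $x' \in \X'_t$, with midpoint $m$, choose $z \in \X$ with the same first coordinate as $m$. Then $Q(m-z) \le 0$, so
\begin{equation} \label{crude}
Q(x-x') ~=~ 2Q(x-z) + 2Q(x'-z) - 4Q(m-z) ~\ge~ -8nt.
\end{equation}
Choose finitely many points $z_i \in \X$ with the same affine span as $\X$, and define
\[
P(x,t) = \sum_i \big(Q(x-z_i) + 2nt\big).
\]
On either flow, each summand is nonnegative. If $P$ and $t$ are bounded, then so is $x$: otherwise a limit of the directions $x/|x|$ would be null and orthogonal to each difference $z_i-z_j$. Now fix $\delta, T > 0$, and suppose that the function
\[
G(x,x',t) ~=~ Q(x-x') + \delta\big(P(x,t) + P(x',t) + t\big) \qquad (x \in \X_t,~ x' \in \X'_t,~ 0 < t \le T)
\]
takes a negative value. By (\ref{crude}), its negative sublevel sets are compact, so it attains its minimum.

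At the minimizer, the second tangent space is the graph, over the first, of a strict contraction $K$ into the normal space. Let $(e_i)$ be an orthonormal basis of right singular vectors for $K$, and let $e'_i$ be the unit tangent vector in the direction $e_i + Ke_i$. Then $(e_i')$ is orthonormal, and $[e_i,e_i'] \ge 1$, so $Q(e_i-e_i') \le 0$. Regard $G$ as a function of $(p,p',t)$, and sum its second derivatives in the $n$ directions corresponding to the pairs $(e_i,e_i')$. By (\ref{flow}) and (\ref{caloric}), the result is
\[
2\sum_i Q(e_i - e_i') + \partial_tG - \delta.
\]
This is negative, since $\partial_tG \le 0$, and that is impossible at a minimizer. Hence $G \ge 0$. Letting $\delta \downarrow 0$ shows that $\X_t \cup \X'_t$ is monotone, so $\X_t = \X'_t$ by maximality.
\finpf

For a set $\X$ that is not reduced, we translate it to contain zero, run the flow in the quotient of Lemma \ref{reduction}, take preimages, and translate back. In all cases, then, we have maximal monotone sets $\X_t$ that are smooth manifolds and satisfy (\ref{gap}). We call them the {\em canonical smoothing} of $\X$.

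\section{Self-concordant operators}
We next translate from graphs to operators. To read the following result, think of the operators $\Psi_t = t\nabla F$ for a barrier $F$. Property (a) is then self-concordance, with its usual constant, (b) says that the barrier parameter is $n$, and (c) is the bound on the duality gap.

\begin{thm}[Universal smoothing] \label{universal}
Consider a maximal monotone operator $\Psi$ on $\Rn$ with reduced graph. The canonical smoothing of that graph consists of the graphs of diffeomorphisms
\[
\Psi_t \colon \inT\dom\Psi \to \inT\rge\Psi \qquad (t>0),
\]
depending smoothly on $t$. For each $t>0$ and $u \in \inT\dom\Psi$, the formula $|a|_u^2 = \ip{a}{D\Psi_t(u)a}/t$ defines a norm, and for all $a,a',b \in \Rn$ the following properties hold:
\begin{enumerate}
\item[{\rm (a)}] $\big|\ip{D^2\Psi_t(u)[a,a']}{b}\big| \le 2t\,|a|_u|a'|_u|b|_u$.
\item[{\rm (b)}] $\big|\ip{\partial_t\Psi_t(u)}{b}\big| \le \sqrt n\,|b|_u$.
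\item[{\rm (c)}] $\ip{\Psi_t(u) - v'}{u-u'} \ge -nt$ for all $(u',v') \in \gph\Psi$.
\end{enumerate}
The smoothing commutes with translations, inversion, Cartesian products, the addition of skew linear maps, and invertible linear changes of variable $\Psi \mapsto L^T\Psi L$. If $\Psi$ is a convex subdifferential, then each $\Psi_t$ is a gradient.
\end{thm}

\pf
The form $Q$ is positive on all nonzero chords and tangent vectors of the spacelike set $\X_t$. The projections $(u,v) \mapsto u$ and $(u,v) \mapsto v$ therefore map $\X_t$ diffeomorphically onto open sets, and $J = D\Psi_t(u)$ has positive definite symmetric part. Property (c) is (\ref{gap}).

To identify the domain, take $(u,v) \in \X_t$, and for $\mu > 0$ write $u = u_\mu + \mu v_\mu$, with $(u_\mu,v_\mu) \in \gph\Psi$. Then (c) gives $|u-u_\mu|^2 \le \mu(nt + |v||u-u_\mu|)$, so $u_\mu \to u$ as $\mu \downarrow 0$. The same argument applies with $\Psi$ and $\Psi_t$ exchanged, so their domains have the same closure. Being nearly convex \cite[Theorem 12.41]{VA}, they have the same interior. The ranges are analogous.

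The tangent vectors to $\X_t$ have the form $e = (a,Ja)$, with $Q(e) = 2t|a|_u^2$. The normals have the form $\nu = (b,-J^Tb)$, with $Q(\nu) = -2t|b|_u^2$. Furthermore,
\[
[h(e,e'),\nu] = \ip{D^2\Psi_t(u)[a,a']}{b} \quad \mbox{and} \quad [H,\nu] = \ip{\partial_t\Psi_t(u)}{b}.
\]
Thus (a) and (b) follow from (\ref{curvature}). Products, and affine maps whose linear part preserves $Q$, take flows satisfying (\ref{gap}) to flows satisfying (\ref{gap}), so the invariance follows from uniqueness. Lastly, the standard graph function of a convex subdifferential is a gradient, because the proximal map is, and $D\varphi_t = (I-J)(I+J)^{-1}$ is symmetric exactly when $J$ is.
\finpf

\subsubsection*{Example: barriers for cones}
In the original variables, the flow (\ref{flow}) is the equation
\[
\partial_t\Psi_t ~=~ \sum_{i,j} \big( (D\Psi_t + D\Psi_t^T)^{-1} \big)_{ij}\, \partial_i\partial_j\Psi_t.
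\]
Suppose $\Psi = N_K$, the normal cone operator for a pointed closed convex cone $K$ with nonempty interior. Its graph contains no line, and is invariant under the map $(u,v) \mapsto (u,\mu v)$, which multiplies both $Q$ and time by $\mu>0$. Uniqueness then shows $\Psi_t = t\nabla F$ for some function $F$, and the flow says that $\log\det\nabla^2F - 2F$ is constant. This is the equation of the canonical barrier, for which (a) and (b) are due to Hildebrand \cite{hildebrand} and Fox \cite{fox}. For $K = \Rn_+$, the manifolds in the introduction satisfy the flow equation and (\ref{gap}), so they are the canonical smoothing.

\subsubsection*{Example: variational inequalities}
Suppose $\Psi = F + N_K$, where now $K$ is a compact convex set with nonempty interior and $F \colon K \to \Rn$ is any continuous monotone map. This operator is maximal monotone and surjective, and its graph contains no line. Hence $u(t) = \Psi_t^{-1}(0)$ defines a smooth curve in $\inT K$, and by (c),
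\[
\sup_{u' \in K}\, \ip{F(u')}{u(t) - u'} ~\le~ nt.
\]
Every such variational inequality therefore has a self-concordant central path, with no compatibility condition on $F$.
\bigskip

No other construction can improve the parameter, even if it abandons gradients.

\begin{prop}[Optimality of the parameter]
Suppose that a spacelike set $\X'$ satisfies $\|S^\nu\|^2 \le 1/(2t)$ for all unit normals, which is property (a), and that $\ip{v-v'}{u-u'} \ge -\epsilon$ for all $(u,v) \in \X'$ and $(u',v') \in \gph N_{\Rn_+}$. Then $\epsilon \ge nt$.
\end{prop}

\pf
Let $r = r(t)$. By Lemma \ref{coordinates}, in any adapted frame we have $\|D\varphi\| \le \frac12$ on the ball of radius $r/2$. Hence $\X'$ is a complete Riemannian manifold. Consider a null vector $w \ne 0$ such that the function $\ell = [\,\cdot\,,w]$ is nonnegative on $\X'$. At each point, the tangential and normal components of $w$ have the same length $c>0$. The first is $\nabla\ell$, and $\nabla^2\ell = [h,w]$ has norm at most $c/r$, so $\log c$ is $(1/r)$-Lipschitz. Along the unit-speed curve of steepest descent, $\ell$ therefore decreases by at least $\int_0^\infty ce^{-s/r}ds$. We deduce $\ell \ge cr$.

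The hypothesis forces $u \ge 0$, $v \le 0$ and $-\ip{u}{v} \le \epsilon$ on $\X'$. The functions $u_i$ and $-v_i$ correspond to null vectors $w$ and $w'$, whose component lengths $c$ and $c'$ satisfy $1 = |[w,w']| \le 2cc'$. Hence $-u_iv_i \ge r^2/2 = t$, and we sum over $i$.
\finpf

\section{A global Newton method for intersecting graphs}
We return to problem (\ref{problem}). For the rest of the paper, $\X$ is any maximal monotone set and $\Y$ is any maximal antimonotone set, and we assume only that there is a point
\[
\bar z \in \X \cap \Y \quad \mbox{with} \quad |\bar z| \le \rho,
\]
for a given $\rho > 0$. We write $(\bar p,\bar q)$ for the standard coordinates of $\bar z$.

Local analysis of semi-linearization involves the curvature of $\X$ and the angle at which it meets $\Y$. In an adapted frame, both are under control: the curvature by (\ref{estimates}), and the angle because $\Y$ is a nonexpansive graph over the normal space. The next result makes this precise.

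\begin{lem}[Uniform semi-linearization error] \label{step}
Let $(\X_t)$ be the canonical smoothing of $\X$, and consider points $x \in \X_t$ and $y \in x + T_{\X_t}(x)$ satisfying $Q(y-x) \le t/50$.
\begin{enumerate}
\item[{\rm (a)}] For all $z \in \X$ we have $Q(y-z) \ge -4nt$.
\item[{\rm (b)}] Suppose $s \le t \le \big(1 + \frac{1}{60\sqrt n}\big)s$. If points $x' \in \X_s$ and $y' \in x' + T_{\X_s}(x')$ satisfy
\[
Q(x'-y) \le 0 \quad \mbox{and} \quad Q(y'-y) \le \frac{s}{450},
\]
then $Q(y'-x') \le s/50$.
\end{enumerate}
\end{lem}

\pf
All the hypotheses and conclusions pass to the quotient in Lemma \ref{reduction}, so we can assume that $\X$ is reduced. We use a frame adapted to $\X_t$ at $x$. Then $y = (p,0)$ with $|p| \le r(t)/10$.

For (a), rescale so that $r(t)=1$, and write $z = (a,b)$. If $|a| \le 1$, then property (\ref{gap}) at $x$ gives $|b|^2 \le 1+n$, so $Q(y-z) \ge -2n$. Otherwise let $\ell = |a|-1$. Since $|\varphi_t(a/|a|)| \le \frac12$, property (\ref{gap}) at the corresponding point of $\X_t$ gives $|b| \le \frac12 + \sqrt{\ell^2+n}$. Hence
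\[
Q(y-z) ~\ge~ (\ell + 0.9)^2 - \big(\ell^2 + \ell + n + \sqrt n + \tfrac14\big) ~\ge~ -2n.
\]
Undoing the scaling proves (a).

For (b), rescale so that $r(s)=1$. In (\ref{estimates}) we then have $\eta \le \frac{1}{120}$, so $|p| \le 0.101$, and for all $a \in \Rn$,
\[
|\varphi_s(a)| \le \tfrac{1}{120} + \tfrac12|a|^2 \quad \mbox{and} \quad \|D\varphi_s(a)\| \le 0.183 + |a|.
\]
Write $x' = (p',\varphi_s(p'))$. By assumption, $|p'-p| \le |\varphi_s(p')|$. Since $\varphi_s$ is nonexpansive, every point $a$ on the segment from $p$ to $p'$ satisfies
\[
|a-p| ~\le~ |\varphi_s(a)| ~\le~ \tfrac{1}{120} + \tfrac12\big(0.101 + |a-p|\big)^2.
\]
This inequality fails when $|a-p| = 0.016$. Hence both $|p'-p|$ and $|\varphi_s(p')|$ are less than $0.016$, and the matrix $M = D\varphi_s(p')$ has norm at most $0.3$. Writing $y'-x' = (d,Md)$, the last hypothesis implies
\[
|p'+d-p| ~\le~ \tfrac{1}{30} + |\varphi_s(p') + Md|.
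\]
Thus $0.7|d| \le \frac{1}{30} + 0.032$, so $Q(y'-x') \le |d|^2 \le \frac{1}{100}$, as required.
\finpf

The lemma allows any restoration satisfying $Q(x'-y) \le 0$. We use the simplest, which fixes the first standard coordinate:
\[
R_t(p,q) = \big(p,\varphi_t(p)\big).
\]
Evaluating $R_t$ amounts to evaluating the resolvent $(I+\Psi_t)^{-1}$. To obtain a starting point, we deform $\Y$ as $t$ decreases. The analysis of that deformation uses the elementary inequality
\begin{equation} \label{elementary}
(\theta\ell + e)^2 - \ell^2 ~\le~ \frac{e^2}{1-\theta^2} ~\le~ \frac{e^2}{1-\theta} \qquad (\ell,e \in \R,~ 0 \le \theta < 1).
\end{equation}

\begin{thm}[Global semi-linearization] \label{global}
Let $\tau = \big(1+\frac{1}{60\sqrt n}\big)^{-1}$. For $k = 0,1,2,\ldots$, define $t_k = 2\rho^2\tau^k/n$ and, in the standard frame,
\[
\Y_k = \big\{ \big((1-\tau^k)p,q\big) : (p,q) \in \Y \big\}.
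\]
Starting from $y_{-1}=0$, the iteration
\[
x_k = R_{t_k}(y_{k-1}), \qquad \{y_k\} = \big(x_k + T_{\X_{t_k}}(x_k)\big) \cap \Y_k
\]
is well defined and generates a bounded sequence $(y_k)$ satisfying
\[
\dist(y_k,\X) \le 3\rho\tau^{k/2} \quad \mbox{and} \quad \dist(y_k,\Y) \le 4\rho\tau^k.
\]
In particular, both distances are at most $\epsilon$ once $k \ge 122\sqrt n\log(4\rho/\epsilon)$.
\end{thm}

\pf
Put $\theta_k = 1-\tau^k$. The tangent space is the graph of a nonexpansive map over the first coordinate, and $\Y_k$ is the graph of a $\theta_k$-contraction over the second. They therefore meet in exactly one point.

We show $Q(y_k-x_k) \le t_k/50$ by induction. Since $x_0 \in \Y_0$, we have $y_0=x_0$. Assume the inequality for $k$, and write $y_k = (\theta_kp,q)$ with $(p,q) \in \Y$. Antimonotonicity and Lemma \ref{step}(a) give
\[
|p-\bar p|^2 ~\le~ |q-\bar q|^2 ~\le~ |\theta_kp - \bar p|^2 + 8\rho^2(1-\theta_k).
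\]
Expanding and dividing by $1-\theta_k$ shows $|p|^2 - 2\rho|p| \le 8\rho^2$, so $|p| \le 4\rho$. Now write $y_{k+1} = (\theta_{k+1}p',q')$ with $(p',q') \in \Y$. We have
\[
|\theta_{k+1}p' - \theta_kp| ~\le~ \theta_{k+1}|q'-q| + 4\rho\,\frac{\tau^{k+1}}{60\sqrt n},
\]
so by (\ref{elementary}),
\[
Q(y_{k+1}-y_k) ~\le~ \frac{16\rho^2\tau^{k+1}}{3600n} ~=~ \frac{t_{k+1}}{450}.
\]
Since $Q(x_{k+1}-y_k) \le 0$, Lemma \ref{step}(b) completes the induction.

The point $(p,q) \in \Y$ lies within a distance $4\rho\tau^k$ of $y_k$. The point $z \in \X$ with the same first coordinate as $y_k$ stays bounded, and by Lemma \ref{step}(a) it satisfies $|y_k-z|^2 = -Q(y_k-z) \le 8\rho^2\tau^k$. Finally, $\log(1/\tau) \ge 1/(61\sqrt n)$.
\finpf

When $\Y$ is affine, each iteration solves one $n$-by-$n$ linear system.

\section{Averaging active sets}
Where $D\varphi=0$, the flow (\ref{flow}) agrees with the heat equation. This suggests a substitute for the flow: average the graph function against a Gaussian, in a frame chosen to make the average derivative small. We now show that a Newton iteration can maintain such a frame by itself.

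Let $\varphi$ and $\psi$ be the standard graph functions of $\X$ and $\Y$. This time we deform $\X$, defining $\X^\theta$ to be the graph of $\theta\varphi$, for $0 \le \theta < 1$. A {\em state} consists of a frame $(y,A,B)$ with origin $y \in \Y$, together with a radius $r \in (0,\rho/\sqrt n\,]$. A state determines the number
\[
\theta = 1 - \frac{nr^2}{\rho^2}
\]
and a nonexpansive map $f \colon \Rn \to \Rn$, through the condition
\begin{equation} \label{restore}
Z(\xi) ~=~ y + r\big(A\xi + Bf(\xi)\big) ~\in~ \X^\theta \qquad (\xi \in \Rn).
\end{equation}

Evaluating $f$ is a resolvent computation for the original operator $\Psi$. Indeed, we must intersect $\X^\theta$ with a translate of the range of $B$. Pulling back by the map $(p,q) \mapsto (p,\theta q)$, we must intersect $\X$ with a translate of an $n$-dimensional subspace on which $Q$ is again negative definite. That subspace is the graph of $-L$, for a matrix $L$ with positive definite symmetric part, so we need one value of $(L+\Psi)^{-1}$. The derivative $Df(\xi)$ exists for almost all $\xi$, and is determined by the tangent space to $\X$ at the resulting point.

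\begin{alg}[Averaged semi-linearization] \label{algorithm}
{\rm
Fix a factor $\lambda > 1$ and a sample size $N$. Start with the standard maps $A$ and $B$, the origin $y = (\psi(0),0)$, and the radius $r = \rho/\sqrt n$. Repeat the following steps.
\begin{itemize}
\item {\em Restore and average.} Draw independent standard Gaussian vectors $\xi_j \in \Rn$, for $j=1,2,\ldots,N$, and compute
\[
\hat m = \frac1N\sum_j f(\xi_j), \qquad \hat M = \frac1N\sum_j Df(\xi_j).
\]
\item {\em Intersect.} Find the vector $d \in \Rn$ for which $y' = y + r\big(Ad + B(\hat m + \hat Md)\big)$ lies in $\Y$.
\item {\em Realign.} With $G = (I - \hat M^T\hat M)^{-1/2}$ and $\tilde G = (I - \hat M\hat M^T)^{-1/2}$, replace the frame by
\[
\big( y',~ (A + B\hat M)G,~ (A\hat M^T + B)\tilde G \big).
\]
\item {\em Shrink.} Replace $r$ by $r/\lambda$.
\end{itemize}
}
\end{alg}

\noindent
Since $\theta<1$, the form $Q$ is positive definite on each tangent space to $\X^\theta$, so $\|\hat M\| < 1$. Hence $d$ exists and is unique, and direct calculation shows that the third step produces a frame. With $N=1$, the second step is precisely the semi-linearization step of \cite{lewis-wylie} for the sets $\X^\theta$ and $\Y$.

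For the analysis, let $\xi$ be a standard Gaussian vector, and write $\|\cdot\|_2$ for the corresponding $L^2$ norm on maps. The orthogonal projection of $f$ onto the affine maps is $\Pi f(\xi) = m + M\xi$, where $m = \Ex f(\xi)$ and $M = \Ex Df(\xi)$. We measure the misalignment of a state by the seminorm
\[
\sigma(f) ~=~ \Big( \|\Pi f\|_2^2 + \tfrac12|m|^2 \Big)^{1/2} ~=~ \Big( \tfrac32|m|^2 + \|M\|_F^2 \Big)^{1/2} ~\le~ 2\|f\|_2.
\]
Every nonexpansive map $f$ satisfies, for all matrices $K$ and vectors $d$,
\begin{align}
\|K(f - \Pi f)\|_2^2 &\le \tfrac12\|K\|_F^2, \label{poincare} \\
|\Ex f(\xi+d) - m - Md| &\le \tfrac12|d|^2. \label{shift}
\end{align}
The first inequality follows by applying, to each component $w$ of $Kf$, the bound $2\|w - \Pi w\|_2^2 \le \Ex|\nabla w|^2$, which is clear from the Hermite expansion. The second holds because $s \mapsto \Ex f(\xi+sd)$ has second derivative $\Ex\big(\ip{\xi}{d}Df(\xi+sd)d\big)$. The factor $\frac12$ in (\ref{poincare}) makes realignment a contraction. In what follows, all implied constants are absolute.

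\begin{lem}[Realignment contracts] \label{realign}
Suppose $\sigma(f) \le \alpha$, and
\begin{equation} \label{sample}
|\hat m - m| \le \alpha^2, \qquad \|\hat M - M\|_F \le \alpha^2,
\end{equation}
where $\alpha>0$ is less than a suitable absolute constant. Then the map $f'$ determined by the new frame and the old radius satisfies $\sigma(f') \le \frac{\sqrt3}{2}\alpha + O(\alpha^2)$.
\end{lem}

\pf
Since $y,y' \in \Y$, we have $|d| \le |\hat m + \hat Md|$, so $|d| \le |m| + O(\alpha^2)$. Both $\|G-I\|_F$ and $\|\tilde G-I\|_F$ are $O(\alpha^2)$. The point with scaled coordinates $(\xi,f'(\xi))$ in the new frame has, in the old frame, the scaled coordinates
\[
a = d + G\xi + \hat M^T\tilde Gf'(\xi) \quad \mbox{and} \quad f(a) = \hat m + \hat M(d + G\xi) + \tilde Gf'(\xi).
\]
In terms of the map $\chi(a) = f(a) - \hat m - \hat Ma$, these equations give
\[
f'(\xi) = \tilde G\,\chi\big(\xi + d + e(\xi) + \tilde e(\xi)\big),
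\]
where
\[
e = \hat M^T\tilde G(f' - \Pi f') \quad \mbox{and} \quad \tilde e = (G-I)\xi + \hat M^T\tilde G\,\Pi f'.
\]
The map $e$ has mean zero, so is orthogonal to the constant $d$. By (\ref{poincare}), it satisfies $\|e\|_2 \le \|M\|_F/\sqrt2 + O(\alpha^2)$. Setting $\kappa = \alpha^2 + \alpha\sigma(f')$, we also have $\|\tilde e\|_2 = O(\kappa)$.

The map $\chi$ has Lipschitz constant at most $1+O(\alpha)$. By (\ref{sample}) and (\ref{shift}), both $\|\Pi\chi\|_2$ and $|\Ex\chi(\xi+d)|$ are $O(\alpha^2)$. Comparing $f'$ first with $\tilde G\chi(\xi)$ and then with $\tilde G\chi(\xi+d)$, we obtain
\[
\|\Pi f'\|_2 \le \Big(|m|^2 + \tfrac12\|M\|_F^2\Big)^{1/2} + O(\kappa)
\quad \mbox{and} \quad
|\Ex f'| \le \tfrac{1}{\sqrt2}\|M\|_F + O(\kappa).
\]
Hence
\[
\sigma(f') ~\le~ \Big(|m|^2 + \tfrac34\|M\|_F^2\Big)^{1/2} + O(\kappa) ~\le~ \tfrac{\sqrt3}{2}\alpha + O\big(\alpha^2 + \alpha\sigma(f')\big),
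\]
and for small $\alpha$ we can absorb the last term in the left-hand side.
\finpf

A well-aligned state plays the role of a point near the central path.

\begin{lem}[Aligned states] \label{aligned}
If a state satisfies $\sigma(f) \le \frac18$, then the following properties hold:
\begin{enumerate}
\item[{\rm (a)}] The first standard coordinate $p(\xi)$ of $Z(\xi)$ satisfies $\Ex|\varphi(p(\xi))|^2 \le 10\rho^2$.
\item[{\rm (b)}] The origin satisfies $|y| = O(\rho)$ and $\dist(y,\X) \le 7\sqrt n\,r$.
\end{enumerate}
\end{lem}

\pf
Consider any point $z \in \E$ satisfying $Q(y-z) \le 0$, and $Q(x-z) \ge -2nr^2$ for all $x \in \X^\theta$. We claim
\begin{equation} \label{mean}
\Ex\,Q\big(Z(\xi)-z\big) ~\le~ Q(y-z) + 3nr^2.
\end{equation}
Write $z = y + r(Aa+Bb)$, so $|a| \le |b|$, and let $d$ be the projection of $a$ onto the unit ball. By (\ref{shift}) we know $|\Ex f(\xi+d)| \le \frac34$. Suppose $|b| \ge 1$. Averaging the assumption on $z$ over the points $x = Z(\xi+d)$, and using Jensen's inequality, gives
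\[
-2n ~\le~ n + |a-d|^2 - |b - \Ex f(\xi+d)|^2 ~\le~ n + (|b|-1)^2 - \big(|b|-\tfrac34\big)^2.
\]
In all cases, then, $|b| \le 7n$. The left-hand side of (\ref{mean}) is at most
\[
r^2\big(n + |a|^2 - |b-m|^2\big) ~\le~ Q(y-z) + r^2\big(n + 2|m||b|\big),
\]
and the claim follows.

For any point $x = (p,\theta q)$ with $q = \varphi(p)$, we have
\[
Q(x - \bar z) ~\ge~ |q-\bar q|^2 - |\theta q - \bar q|^2 ~\ge~ (1-\theta)\big(\tfrac12|q|^2 - 2\rho^2\big).
\]
Since $(1-\theta)\rho^2 = nr^2$ and $y,\bar z \in \Y$, we can apply (\ref{mean}) with $z = \bar z$. Combining it with the last display proves (a).

Next, (\ref{mean}) implies $Q(y-z) \ge -3nr^2$ for all $z \in \X^\theta$, since its left-hand side is then nonnegative. Write $y = (p,q)$ in the standard frame. We have shown
\begin{equation} \label{enlarged}
|q - \theta\varphi(a)|^2 ~\le~ |p-a|^2 + 3(1-\theta)\rho^2 \quad \mbox{for all}~ a \in \Rn.
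\end{equation}
If $\ell = |p-\bar p|$ is positive, then choosing $a = (p+\bar p)/2$ gives
\[
\ell ~\le~ |q-\bar q| ~\le~ \Big( \frac{\ell}{2} + \frac{3(1-\theta)\rho^2}{\ell} \Big) + \frac{\theta\ell}{2} + (1-\theta)\rho.
\]
Thus $\ell^2 \le 2\rho\ell + 6\rho^2$, so $\ell \le 4\rho$ and $|\varphi(p)| \le 5\rho$. Choosing $a=p$ in (\ref{enlarged}) now shows
\[
|q - \varphi(p)| ~\le~ \sqrt{3(1-\theta)}\,\rho + 5(1-\theta)\rho ~\le~ 7\sqrt n\,r,
\]
which proves (b).
\finpf

\begin{thm}[Global convergence of the averaged method] \label{averaged}
There exist absolute constants $c,C>0$ with the following property. Given any integer $K \ge 1$ and any $\beta \in (0,1)$, run Algorithm \ref{algorithm} with
\[
\lambda = 1 + \frac{c}{\sqrt n} \quad \mbox{and} \quad N \ge Cn\log\frac{2K}{\beta}.
\]
Then, with probability at least $1-\beta$, the successive origins $y_k \in \Y$ have norm $O(\rho)$ and satisfy
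\[
\dist(y_k,\X) ~\le~ 7\rho\Big(1+\frac{c}{\sqrt n}\Big)^{-k} \quad \mbox{for}~ k = 0,1,\ldots,K.
\]
\end{thm}

\pf
Fix a small absolute constant $\alpha \le \frac18$, and set $c = \alpha^2$. Conditionally on the current state, each of the errors in (\ref{sample}) has mean at most $\sqrt{n/N}$, by the Gaussian Poincar\'e inequality and the bound $\|Df\|_F^2 \le n$. The first error is an $N^{-1/2}$-Lipschitz function of the sample, and the second changes by at most $2\sqrt n/N$ when we change one $\xi_j$. By Gaussian concentration and the bounded differences inequality \cite{BLM}, each exceeds its mean by $s$ with probability at most $\exp(-Ns^2/(2n))$. For large $C$, therefore, (\ref{sample}) holds at all $K$ iterations with probability at least $1-\beta$.

On that event, we show by induction that $\sigma(f) \le \alpha$ at every iteration. The result then follows from Lemma \ref{aligned}(b). Initially $\theta=0$ and $f=0$. Assuming $\sigma(f) \le \alpha$, Lemma \ref{realign} gives
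\[
\sigma(f') ~\le~ \tfrac{\sqrt3}{2}\alpha + O(\alpha^2) ~\le~ \alpha.
\]
Shrinking the radius increases $\theta$ to a value $\theta'$ satisfying
\[
\theta' - \theta ~=~ (\lambda^2-1)(1-\theta') ~\le~ \frac{3c}{\sqrt n}(1-\theta').
\]
In the new frame, with the old radius, define $f''$ as in (\ref{restore}), but using the set $\X^{\theta'}$. For each $\xi$, the maps $f'$ and $f''$ give points $(p',\theta\varphi(p'))$ and $(p'',\theta'\varphi(p''))$, in standard coordinates. Evaluating $-Q$ on their difference in each of the two frames, and using (\ref{elementary}), shows
\[
r^2|f''(\xi) - f'(\xi)|^2 ~=~ |\theta'\varphi(p'') - \theta\varphi(p')|^2 - |p''-p'|^2 ~\le~ \frac{(\theta'-\theta)^2}{1-\theta'}|\varphi(p')|^2.
\]
By Lemma \ref{aligned}(a), applied to $f'$, we deduce $\|f''-f'\|_2^2 \le 90c^2$. Finally, the map for the next state is $\xi \mapsto \lambda f''(\xi/\lambda)$, whose $L^2$ distance from $\lambda f''$ is at most $(\lambda-1)\sqrt n = c$. Its misalignment is therefore at most
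\[
\lambda\big(\sigma(f') + 20c\big) + 2c ~\le~ \tfrac{\sqrt3}{2}\alpha + O(\alpha^2) ~\le~ \alpha,
\]
completing the induction.
\finpf

If $\Psi$ is a Cartesian product, then the initial frame splits into blocks. Hence so does $f$, so $\hat M$ is block diagonal, and by induction every frame splits. The algorithm only ever calls resolvents of the individual factors.

\subsubsection*{Example: complementarity}
For the problem in the introduction, the matrix $L$ is diagonal, and each resolvent just takes the positive part of a vector. Each sample $\xi_j$ thus proposes an active set, and the $i$th diagonal entry of $\hat M$ is an affine function of the fraction of proposals in which constraint $i$ is active. This active-set method, with no barrier and no interior point, matches the order $\sqrt n\log(\rho/\epsilon)$ of the number of linear systems in \cite{KMY}.

\subsubsection*{Example: sums of operators}
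To find a zero of $\Psi_1+\Psi_2$, for arbitrary maximal monotone operators on $\Rn$, take
\[
\Psi = \Psi_1 \times \Psi_2 \quad \mbox{and} \quad \Y = \big\{ \big((u,u),(v,-v)\big) : u,v \in \Rn \big\}.
\]
Each iteration consists of one batch of independent resolvent evaluations, with derivatives, for $\Psi_1$ and $\Psi_2$ separately, followed by linear algebra. With high probability, $O(\sqrt n\log(\rho/\epsilon))$ batches produce a pair $(u,v)$ within $\epsilon$ of $\gph\Psi_1$, with $(u,-v)$ within $\epsilon$ of $\gph\Psi_2$. No constraint qualification is needed, and the sum need not be maximal.
\bigskip

To end, suppose as in \cite{lewis-wylie} that $\X$ and $\Y$ are $C^{(2)}$-manifolds around $\bar z$, meeting transversally there. The fixed points of the nonexpansive map $\psi \circ \varphi$ form a convex set, so $\bar z$ is the only point of $\X \cap \Y$. Transversality and compactness then give a constant $\gamma$ such that
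\[
|y - \bar z| ~\le~ \gamma\big(\dist(y,\X) + \dist(y,\Y)\big)
\]
on a ball containing the iterates of either of our methods. Both methods therefore come within any distance $\delta$ of $\bar z$ after $O(\sqrt n\log(\gamma\rho/\delta))$ steps. If $\delta$ is small enough for the local theory of \cite[Section 3]{lewis-wylie}, then $O(\log\log(1/\epsilon))$ ordinary semi-linearization steps finish the computation. For monotone problems, both phases of an active-set method can thus consist of linearizing one graph and intersecting with the other, and the first phase depends only logarithmically on the conditioning of the second.

\begin{thebibliography}{99}

\bibitem{andrews-baker}
B.~Andrews and C.~Baker.
\newblock Mean curvature flow of pinched submanifolds to spheres.
\newblock {\em J. Differential Geom.}, 85:357--395, 2010.

\bibitem{BLM}
S.~Boucheron, G.~Lugosi, and P.~Massart.
\newblock {\em Concentration Inequalities}.
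\newblock Oxford University Press, 2013.

\bibitem{bubeck-eldan}
S.~Bubeck and R.~Eldan.
\newblock The entropic barrier: exponential families, log-concave geometry, and self-concordance.
\newblock {\em Math. Oper. Res.}, 44:264--276, 2019.

\bibitem{calabi}
E.~Calabi.
\newblock Complete affine hyperspheres, I.
\newblock {\em Symposia Mathematica}, 10:19--38, 1972.

\bibitem{dai}
Y.-H. Dai, R.~Diao, X.-W. Liu, and R.-J. Zhang.
\newblock Polynomial iteration complexity of a path-following smoothing Newton method for symmetric cone programming.
\newblock {\tt arXiv:2604.04376}, 2026.

\bibitem{ecker}
K.~Ecker.
\newblock Interior estimates and longtime solutions for mean curvature flow of noncompact spacelike hypersurfaces in Minkowski space.
\newblock {\em J. Differential Geom.}, 46:481--498, 1997.

\bibitem{fitzpatrick}
S.~Fitzpatrick.
\newblock Representing monotone operators by convex functions.
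\newblock {\em Proc. Centre Math. Anal. Austral. Nat. Univ.}, 20:59--65, 1988.

\bibitem{fox}
D.J.F. Fox.
\newblock A Schwarz lemma for K\"ahler affine metrics and the canonical potential of a proper convex cone.
\newblock {\em Ann. Mat. Pura Appl.}, 194:1--42, 2015.

\bibitem{posterior}
\'A.F. Garc\'{\i}a-Fern\'andez, L.~Svensson, M.R. Morelande, and S.~S\"arkk\"a.
\newblock Posterior linearization filter: principles and implementation using sigma points.
\newblock {\em IEEE Trans. Signal Process.}, 63:5561--5573, 2015.

\bibitem{gfrerer-outrata}
H.~Gfrerer and J.V. Outrata.
\newblock On a semismooth$^*$ Newton method for solving generalized equations.
\newblock {\em SIAM J. Optim.}, 31:489--517, 2021.

\bibitem{halpern}
B.~Halpern.
\newblock Fixed points of nonexpanding maps.
\newblock {\em Bull. Amer. Math. Soc.}, 73:957--961, 1967.

\bibitem{hildebrand-projective}
R.~Hildebrand.
\newblock Barriers on projective convex sets.
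\newblock {\em Discrete Contin. Dyn. Syst.}, Supplement, 672--683, 2011.

\bibitem{hildebrand}
R.~Hildebrand.
\newblock Canonical barriers on convex cones.
\newblock {\em Math. Oper. Res.}, 39:841--850, 2014.

\bibitem{huang}
R.~Huang.
\newblock Lagrangian mean curvature flow in pseudo-Euclidean space.
\newblock {\em Chin. Ann. Math. Ser. B}, 32:187--200, 2011.

\bibitem{ishihara}
T.~Ishihara.
\newblock Maximal spacelike submanifolds of a pseudo-Riemannian space of constant curvature.
\newblock {\em Michigan Math. J.}, 35:345--352, 1988.

\bibitem{KMW}
Y.-H. Kim, R.J. McCann, and M.~Warren.
\newblock Pseudo-Riemannian geometry calibrates optimal transportation.
\newblock {\em Math. Res. Lett.}, 17:1183--1197, 2010.

\bibitem{KMY}
M.~Kojima, S.~Mizuno, and A.~Yoshise.
\newblock A polynomial-time algorithm for a class of linear complementarity problems.
\newblock {\em Math. Program.}, 44:1--26, 1989.

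\bibitem{krylov}
N.V. Krylov.
\newblock {\em Lectures on Elliptic and Parabolic Equations in H\"older Spaces}.
\newblock American Mathematical Society, 1996.

\bibitem{lambert-lotay}
B.~Lambert and J.D. Lotay.
\newblock Spacelike mean curvature flow.
\newblock {\em J. Geom. Anal.}, 31:1291--1359, 2021.

\bibitem{lee-yue}
Y.T. Lee and M.-C. Yue.
\newblock Universal barrier is $n$-self-concordant.
\newblock {\em Math. Oper. Res.}, 46:1129--1148, 2021.

\bibitem{Lewis-active}
A.S. Lewis.
\newblock Active sets, nonsmoothness, and sensitivity.
\newblock {\em SIAM J. Optim.}, 13:702--725, 2002.

\bibitem{lewis-wylie}
A.S. Lewis and C.~Wylie.
\newblock Active-set Newton methods and partial smoothness.
\newblock {\em Math. Oper. Res.}, 46:712--725, 2021.

\bibitem{lieder}
F.~Lieder.
\newblock On the convergence rate of the Halpern-iteration.
\newblock {\em Optim. Lett.}, 15:405--418, 2021.

\bibitem{lunardi}
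A.~Lunardi.
\newblock {\em Analytic Semigroups and Optimal Regularity in Parabolic Problems}.
\newblock Birkh\"auser, Basel, 1995.

\bibitem{nemirovski}
A.~Nemirovski.
\newblock On self-concordant convex-concave functions.
\newblock {\em Optim. Methods Softw.}, 11:303--384, 1999.

\bibitem{NOR}
A.~Nemirovski, S.~Onn, and U.G. Rothblum.
\newblock Accuracy certificates for computational problems with convex structure.
\newblock {\em Math. Oper. Res.}, 35:52--78, 2010.

\bibitem{NN}
Y.~Nesterov and A.~Nemirovskii.
\newblock {\em Interior-Point Polynomial Algorithms in Convex Programming}.
\newblock SIAM, Philadelphia, 1994.

\bibitem{nghia}
T.T.A. Nghia, N.V. Vo, and K.V.H. Vu.
\newblock A globally convergent Newton method for nonsmooth optimization in the absence of smooth surrogates.
\newblock {\tt arXiv:2610.31992}, 2026.

\bibitem{VA}
R.T. Rockafellar and R.J-B. Wets.
\newblock {\em Variational Analysis}.
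\newblock Springer, Berlin, 1998.

\bibitem{roubal}
T.~Roubal.
\newblock On semilocal convergence of a semismooth$^*$ Newton method.
\newblock {\tt arXiv:2611.32177}, 2026.

\bibitem{SST}
A.~Seppi, G.~Smith, and J.~Toulisse.
\newblock On complete maximal submanifolds in pseudo-hyperbolic space.
\newblock {\tt arXiv:2305.15103}, 2023.

\bibitem{taylor}
M.E. Taylor.
\newblock {\em Partial Differential Equations III: Nonlinear Equations}.
\newblock Springer, New York, second edition, 2011.

\end{thebibliography}

\end{document}
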